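\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\xx}{\mathbf{x}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Kazhdan groups with prescribed endomorphisms]
{Finitely presented Kazhdan groups with prescribed endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The endomorphisms of a group, taken up to conjugation, form a monoid. We show that the monoids arising in this way from finitely presented groups are exactly the recursively presented monoids with zero, and that each of them arises from a finitely presented group with property~$T$.

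It follows that every recursively presented category with zero morphisms is a full subcategory of the category of finitely presented Kazhdan groups and conjugacy classes of homomorphisms.

The groups are assembled from copies of one group, placed at the vertices of an expander.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how the endomorphisms of a finitely presented group can compose, and shows that property~$T$ imposes no further restriction. For a group $G$, let $\EE(G)$ be the monoid of endomorphisms of $G$ modulo inner automorphisms. Its group of units is $\Out(G)$, and the trivial endomorphism is a zero element.

Paulin \cite{Pau} proved that $\Out(G)$ is finite when $G$ is hyperbolic and has property~$T$. Ollivier and Wise \cite{OW} showed that hyperbolicity is essential. They embedded any countable group in the outer automorphism group of a Kazhdan group, built non-Hopfian and non-coHopfian Kazhdan groups, and asked which of these phenomena occur for finitely presented groups. Cornulier \cite{Cor} found finitely presented Kazhdan groups with infinite outer automorphism group, and non-Hopfian ones, starting from arithmetic groups.

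The general realization theorems in this subject do not give finite presentations. Every group is an outer automorphism group \cite{Mat}, and every countable group is $\Out(G)$ for a finitely generated $G$ \cite{BW}, which can be taken Kazhdan \cite{Min} (see also \cite{BO}). The closest result on endomorphisms is Prze\'zdziecki's almost full embedding of the category of graphs in the category of groups \cite{Prz}. It realizes as $\EE(G)$ any monoid with a new zero adjoined, but the group is finitely generated only when the graph is finite.

A countable monoid is \emph{recursively presented} if it has a presentation with generators $x_1,x_2,\dots$ and a recursively enumerable set of relations. We prove the following in section~\ref{sec:main}.

\begin{thm}\label{thm:main}
For a monoid $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is recursively presented and has a zero.
\item $M\cong\EE(G)$ for some finitely presented group $G$.
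\item $M\cong\EE(G)$ for some finitely presented group $G$ with property~$T$.
\end{enumerate}
Moreover, the isomorphism in {\rm(3)} can be induced by an action of $M$ on $G$.
\end{thm}

Let $\CC$ be a countable category with zero morphisms. We form a monoid $M(\CC)$ from its morphisms by identifying all the zero morphisms, setting undefined composites equal to zero, and adjoining an identity. We call $\CC$ recursively presented if $M(\CC)$ is. The category of all finitely presented groups and their homomorphisms is an example. Passing to retracts gives the next two results (section~\ref{sec:retracts}).

\begin{thm}\label{thm:cat}
Let $\CC$ be a recursively presented category with zero morphisms. There is a functor $U\mapsto G_U$ from $\CC$ to finitely presented Kazhdan groups that induces bijections
\[
\CC(U,U')\longrightarrow \Hom(G_U,G_{U'})/\text{conjugation}.
\]
All the $G_U$ are retracts of one finitely presented Kazhdan group.
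\end{thm}

\begin{cor}\label{cor:examples}
Among finitely presented Kazhdan groups there are:
\begin{enumerate}
\item for each recursively presented group $Q$, a group $G$ with $\Out(G)\cong Q$ whose nontrivial endomorphisms are all automorphisms;
\item a group that is isomorphic to a proper retract of itself, and so is neither Hopfian nor coHopfian;
\item a group having infinitely many nontrivial retracts, with no nontrivial homomorphism between any two of them.
\end{enumerate}
\end{cor}

The same construction settles the finitely generated case.

\begin{thm}\label{thm:countable}
Every countable monoid with zero is isomorphic to $\EE(G)$ for some group $G$ with property~$T$.
\end{thm}

It is easy to make $M$ act on a finitely generated group. Higman's embedding theorem \cite{Hig} then derives the relations of that group from finitely many others, but it uses new generators on which $M$ does not act. We cannot let $M$ fix them, since a product of nonzero elements of $M$ may be zero. So we must adjoin all their $M$-translates, and we again have infinitely many relations.

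To end this regress, we arrange that the new relations are copies of the old ones (section~\ref{sec:site}). We then take many copies of the resulting group, and identify each new set of relations with a diagonal product of old sets belonging to other copies. Identifications with diagonals also yield property~$T$, provided that they follow the pattern of an expander (section~\ref{sec:T}).

Several ingredients have precedents. Bartholdi and Mikhailov \cite{BM} glue copies of a group to the factors and diagonals of its square along a graph of girth at least $12$, and Proposition~\ref{prop:cone} is the curvature argument that they use. Fournier-Facio, Sauer and Schesler \cite{FSS} obtain property~$T$ from a related ``absorption'' condition, in which a generator is conjugate to a product of two of its copies. Our estimate has the usual form of a spectral criterion, as in \cite{DJ,Zuk}. The idea of pinning down homomorphisms with a Mathieu group and its subgroup of order $55$ appears in \cite{Prz}.

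\section{Cones and frames}

\subsection{The cone on a graph of groups}
The \emph{colimit} of a graph of groups is the free product of its vertex groups, modulo the identifications given by the edge groups. There are no stable letters.

\begin{prop}\label{prop:cone}
Let $\Gamma$ be a finite bipartite graph of girth at least $12$, whose two kinds of vertices are called low and high. Consider a graph of groups on $\Gamma$ such that, at each high vertex, the groups of any two distinct edges intersect trivially.

Then the vertex groups embed in the colimit $G$, and $G$ acts on a CAT(0) complex $X\supset\Gamma$. The vertices and edges of $\Gamma$ lie in distinct orbits and have the given groups as stabilizers. Points outside $G\Gamma$ have trivial stabilizer. Moreover:
\begin{enumerate}
\item Every finite subgroup of $G$ fixes a vertex of $G\Gamma$.
\item If a nontrivial subgroup fixes two vertices, then the geodesic between them is a path of fixed edges of $G\Gamma$.
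\item The groups of two adjacent vertices of $\Gamma$ intersect in the edge group. If two edges of $\Gamma$ join a low vertex to $\beta$ and $\beta'$, then $G_\beta\cap G_{\beta'}$ lies in both edge groups.
\end{enumerate}
\end{prop}

\begin{proof}
Form the cone on $\Gamma$ and give the new cells trivial groups. This is a simple complex of groups with direct limit $G$. Make each triangle Euclidean, with angles $\pi/6$ at the apex, $\pi/2$ at the low vertex and $\pi/3$ at the high vertex.

The link of the apex is $\Gamma$. The link of a vertex $u\in\Gamma$ in the local development is the bipartite graph that joins each $g\in G_u$ to the coset $gG_\epsilon$, for each edge $\epsilon$ at $u$. Its girth is at least $4$, and at least $6$ when the edge groups intersect trivially in pairs. So no link has a cycle shorter than $2\pi$. By \cite[Theorem II.12.28]{BH} the complex is strictly developable and its development $X$ is CAT(0).

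Now (1) is the fixed point theorem for finite groups, and (2) follows from uniqueness of geodesics. So does (3), because two edges of $\Gamma$ at a low vertex make an angle $\pi$ and therefore form a geodesic.
\end{proof}

\subsection{Groups on which $M$ acts}
From now on $M$ is a countable monoid with a zero $0\neq1$. An \emph{$M$-group} is a group on which $M$ acts on the left by endomorphisms, with $1$ acting as the identity and $0$ as the trivial endomorphism. We write $g_m$ for the image of $g$ under $m$, and likewise for subgroups.

For a group $A$, let $A^M$ be the free product of copies $A_m$ of $A$, one for each $m\neq0$. It is an $M$-group: $k$ maps $A_m$ identically onto $A_{km}$, or kills it if $km=0$. We identify $A$ with $A_1$.

\begin{lem}\label{lem:B}
There is a torsion-free $M$-group $B$, generated as a group by two elements $b,c$, such that the $b_m$ with $m\neq0$ freely generate a free group, and some $M$-automorphism exchanges $b$ and $c$. If $M$ is recursively presented, then so is $B$.
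\end{lem}

\begin{proof}
List the elements of $M$ as $p_1,p_2,\dots$, with repetitions allowed, and put
\[
w_j(x,y)=xy^{100j+1}xy^{100j+2}\cdots xy^{100j+100}.
\]
With the convention $b_0=c_0=1$, let
\[
B=\langle\, b_m,c_m \mid b_{mp_j}=w_j(b_m,c_m),\ c_{mp_j}=w_j(c_m,b_m)\quad (m\neq0,\ j\geq1)\,\rangle .
\]
The action of $M$ and the exchange are visible in the presentation, and $b=b_1$, $c=c_1$ generate.

After cyclic reduction, each relator differs from a positive word $w_j$ by at most one inserted or deleted letter. A subword $xy^kx$ of one of these positive words determines the word and its position in it. Cutting a piece at the starting points of the two relators leaves at most three parts, none containing such a subword. Hence a piece in a relator of index $j$ has length at most $3(200j+201)+2$, whereas the relator has length more than $10000j+5000$. The presentation is therefore $C'(\frac16)$, and no relator is a proper power. So $B$ is torsion-free, and the $b_m$ are free by Greendlinger's lemma \cite[Chapter V]{LS}.

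If $M$ is recursively presented, we take the $p_j$ to be the words in its generators and index the generators of $B$ by such words too. We then add the relations between generators that come from equalities in $M$. These are recursively enumerable.
\end{proof}

A \emph{frame} for an element $z$ of an $M$-group is an $M$-embedding of $B$ that sends $b$ to $z$. We write $B_z$ for its image. A frame places all the $z_m$ in a finitely generated $M$-subgroup.

Let $K$ be an $M$-group and $Z$ a finite family of elements such that, for each $z\in Z$, the $z_m$ with $m\neq0$ freely generate a free group $\langle z\rangle^M$. Let $K[Z]$ be the $M$-group obtained by amalgamating a new frame $B_z$ to $K$ along $\langle z\rangle^M$, for each $z\in Z$. The normal form theorem for amalgams gives two facts:
\begin{enumerate}
\item[(F1)] If an $M$-subgroup $K'\leq K$ contains $Z'\subset Z$, then $K'[Z']$ embeds in $K[Z]$ and meets $K$ in $K'$.
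\item[(F2)] If $Z',Z''\subset Z$ are disjoint, then $K[Z']\cap K[Z'']=K$.
\end{enumerate}

We will mainly use the group
\[
\Theta=\langle x,y\rangle^M[x,y,xy]=\langle\, B_x,B_y,B_z\mid x_my_m=z_m\ (m\neq0)\,\rangle ,
\]
where $\langle x,y\rangle$ is free. It is torsion-free. It is generated by the sextuple $\xx$ formed by the generators of its three frames, and by the symmetry of $B$ each entry of $\xx$ has a frame in $\Theta$. Let $R$ be the set of all words in six letters that vanish on $\xx$. If $M$ is recursively presented, then $R$ is recursively enumerable.

\section{The T construction}\label{sec:T}

The copies of our group will be placed on the following graph, which is built in section~\ref{sec:graph}.

\begin{prop}\label{prop:graph}
Let $n-1$ be a prime congruent to $1$ modulo $4$, and let $\JJ$ be a family of subsets of $\{1,\dots,n\}$ containing those of size $1$ or $2$. There are finite sets $V$ and $W=\{\beta_1,\dots,\beta_\ell\}$, and bijections $\sigma_J:W\to V$ for $J\in\JJ$, such that:
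\begin{enumerate}
\item The edges from $\beta$ to $\sigma_1(\beta),\dots,\sigma_n(\beta)$, for $\beta\in W$, form a connected bipartite graph whose eigenvalues other than $\pm n$ have modulus at most $2\sqrt{n-1}$.
\item Let $\Gamma$ have an edge from $\beta$ to $\sigma_J(\beta)$ for all $\beta\in W$ and $J\in\JJ$, and a new path of length two from $\beta_k$ to $\beta_{k+1}$ for all $k<\ell$. Then $\Gamma$ has girth at least $12$.
\end{enumerate}
\end{prop}

Here $\sigma_i$ and $\sigma_{ij}$ stand for $\sigma_{\{i\}}$ and $\sigma_{\{i,j\}}$. We call the elements of $V$ \emph{sites}, those of $W$ \emph{blocks}, and the midpoints of the new paths \emph{connectors}.

\begin{prop}\label{prop:T}
Suppose that $n\geq30$. Let $C$ be a finitely generated group, and let $G$ be generated by the images of homomorphisms $x\mapsto x^{(v)}$ from $C$, one for each site $v$. Suppose that for every block $\beta$, all $i\neq j$ and all $x,y\in C$,
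\[
[x^{(\sigma_i\beta)},y^{(\sigma_j\beta)}]=1
\qquad\text{and}\qquad
x^{(\sigma_{ij}\beta)}=x^{(\sigma_i\beta)}x^{(\sigma_j\beta)} .
\]
Then $G$ has property~$T$.
\end{prop}

\begin{proof}
For $A\leq C$, let $T(A)$ be the subgroup generated by all the $A^{(v)}$. Since $T(1)$ is trivial, it suffices to show that if $T(A)$ has property~$T$ and $x\in C$, then $T(\langle A,x\rangle)$ has property~$T$.

Let $\pi$ be a unitary representation of the latter group with no nonzero invariant vector. Let $Q_v$ be the projection onto the orthogonal complement of the $A^{(v)}$-invariant vectors, and put
\[
\Delta_v=1-\operatorname{Re}\pi(x^{(v)}),\qquad Y_v=\operatorname{Im}\pi(x^{(v)}),\qquad D_v=Q_v+\Delta_v .
\]
Let $Q,\Delta,D$ be the averages of $Q_v,\Delta_v,D_v$ over $V$. When a block $\beta$ is given, the subscripts $i$ and $ij$ refer to the sites $\sigma_i\beta$ and $\sigma_{ij}\beta$.

We apply Proposition~\ref{prop:graph}(1) to the vector-valued functions $v\mapsto D_v\xi$. As $0\leq D_v\leq3$, this gives
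\begin{equation}\label{eq:upper}
\avg_\beta\Big(\frac1n\sum_iD_i\Big)^2\leq D^2+\frac{4(n-1)}{n^2}\avg_v D_v^2\leq D^2+\frac{12(n-1)}{n^2}D .
\end{equation}

We next bound the left side from below. Operators with different subscripts $i,j$ commute, and a product of commuting positive operators is positive. Hence
\[
\Big(\sum_iD_i\Big)^2\geq\sum_{i\neq j}(Q_iQ_j+\Delta_i\Delta_j).
\]
The range of $Q_i(1-Q_j)$ is invariant under both copies of $A$. On it the $j$-th copy acts trivially and the $i$-th has no invariant vector, so the diagonal copy has no invariant vector. Thus $Q_{ij}\geq Q_i(1-Q_j)+Q_j(1-Q_i)$, that is,
\[
2Q_iQ_j\geq Q_i+Q_j-Q_{ij}.
\]
We also have $\Delta_i\Delta_j=\Delta_i+\Delta_j-\Delta_{ij}+Y_iY_j$, and
\[
\sum_{i\neq j}Y_iY_j\geq-\sum_iY_i^2\geq-2\sum_i\Delta_i .
\]
Now average over $\beta$. Since every $\sigma_i$ and $\sigma_{ij}$ is a bijection,
\begin{equation}\label{eq:lower}
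\avg_\beta\Big(\sum_iD_i\Big)^2\geq\frac{n(n-1)}2Q+n(n-3)\Delta\geq\frac{n(n-1)}2D .
\end{equation}

By \eqref{eq:upper} and \eqref{eq:lower}, $D^2\geq\kappa D$ with $\kappa=(n-1)(n-24)/2n^2>0$. A vector in the kernel of $D$ is invariant, so the kernel is zero and $D\geq\kappa$.

Suppose that $\pi$ has almost invariant unit vectors. Because $T(A)$ has property~$T$, they can be taken $T(A)$-invariant \cite[Proposition 1.1.9]{BHV}. For such vectors $\langle D\xi,\xi\rangle=\langle\Delta\xi,\xi\rangle$ tends to $0$, a contradiction.
\end{proof}

\section{A group whose relations repeat}\label{sec:site}

We now build the group $C$ that will sit at each site.

Let $S$ be the Mathieu group $M_{11}$. It is simple of order $7920$, all its automorphisms are inner, and the normalizers of its Sylow $11$- and $5$-subgroups have orders $55$ and $20$ \cite{Atlas}. Let $E$ be a subgroup of order $55$. It is self-normalizing and unique up to conjugacy. It is nonabelian, so its centre is trivial and $\Out(E)$ has order $2$.

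There are $144$ conjugates of $E$, and each of the $396$ subgroups of order $5$ lies in $144\cdot11/396=4$ of them. So at most $33$ other conjugates meet $E$ nontrivially. Fix a conjugate $E'$ with $E\cap E'=1$, an isomorphism $\theta:E\to E'$ that is not induced by conjugation in $S$, and an element $e\neq1$ of $E$.

\begin{prop}\label{prop:C}
Suppose that $M$ is recursively presented. There are an $M$-group $C\geq S$, an element $h\in C$, and $M$-embeddings $\iota_0,\dots,\iota_r:\Theta\to C$ such that:
\begin{enumerate}
\item $C$ is presented on the entries of the sextuples $\iota_k\xx$ by the relators $R(\iota_k\xx)$, for $0\leq k\leq r$.
\item The relators $R(\iota_0\xx)$ follow from finitely many relations of $C$.
\item $S_m\cong S$ for $m\neq0$. For each nontrivial finite subgroup of $C$ there are exactly one $m$ and one coset $gS_m$ such that the subgroup lies in $gS_mg^{-1}$.
\item There are finitely generated $M$-subgroups $P\geq E$ and $P'\geq E'$ with $P\cap P'=1$, and $\theta$ extends to an $M$-isomorphism $P\to P'$. Every finite subgroup of $P$ is conjugate in $P$ into some $E_m$.
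\item The elements $h$, $eh$ and $[e,h]$ have frames. If $m\neq0$, $y\in B_h$ and $e_my\in B_{eh}$, then $y=h_m$.
\end{enumerate}
\end{prop}

The sextuples in (1) are allowed to share entries.

\begin{proof}
\emph{Deriving the relations of $\Theta$.} This step is Higman's rope trick. Let $F$ be free on letters $f_x$, for $x\in\xx$, so that $\Theta=F/R$. Let $\bar F$ be a second copy of $F$. The double $F*_R\bar F$ is finitely generated, recursively presented and torsion-free. It therefore embeds in a torsion-free finitely presented group $L$ (Higman's theorem \cite{Hig}; see \cite{Chi} for torsion). Put
\[
H=\langle\, L,\ \xx,\ t\mid [L,x]=1,\ tf_xt^{-1}=f_xx,\ t\bar f_xt^{-1}=\bar f_x\quad(x\in\xx)\,\rangle .
\]
This group is finitely presented. If $w\in R$, then $w(f)=w(\bar f)$ in $L$. Conjugating by $t$ gives $w(f)w(\xx)=w(\bar f)$, so $w(\xx)=1$ in $H$.

Let $C_1$ be the $M$-group obtained from $\Theta*H^M$ by identifying the two meanings of $x_m$, for all $x\in\xx$ and $m\neq0$. For a given $m$, adjoining $H_m$ amounts to amalgamating $\Theta$, along its subgroup $\Theta_m$, with an HNN extension of $L\times\Theta_m$. The stable letter conjugates $F*_R\bar F$ to the graph of the homomorphism $f_x\mapsto x_m$, $\bar f_x\mapsto1$. Hence $C_1$ is torsion-free and $\Theta$ embeds in it. This embedding will be $\iota_0$, and the finitely many relations of $H_1$ will give (2).

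\emph{Adding the finite groups.} Let $A_0=S*\langle h\rangle*\langle h'\rangle$, where $h,h'$ have infinite order. Put
\[
Z_0=Eh\cup E'h'\cup\{[e,h]\},\qquad C_2=C_1*A_0^M[Z_0].
\]
Let $P=(E*\langle h\rangle)^M[Eh]$ and $P'=(E'*\langle h'\rangle)^M[E'h']$. These groups are generated by their frames, so they are finitely generated. By (F1) and (F2) they embed in $A_0^M[Z_0]$ and intersect trivially. Sending $h$ to $h'$ extends $\theta$, and finite subgroups of amalgams are conjugate into factors. This gives (4).

For (5), fact (F2) shows that $y\in\langle h\rangle^M$ and $e_my\in\langle eh\rangle^M$. Write $y$ as a reduced word $w$ in the $h_k$. Killing $S^M$ shows that $e_my$ is the same word in the $e_kh_k$. The normal form of this last element in $A_0^M$ has exactly $|w|$ syllables from the groups $S_k$, while that of $e_my$ has one, namely its initial syllable $e_m$. So $w=h_m$.

\emph{Triangulating.} The group $A=H*A_0$ is finitely presented. Choose a finite simplicial $2$-complex with fundamental group $A$ at a base vertex, in which every edge lies in a triangle. For each $z\in\xx\cup Z_0$, add a loop labelled $z$ at the base vertex and a disc identifying it with a nonempty edge path that represents $z$. Triangulate each such disc by coning from a new vertex.

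Number the vertices $0,\dots,q$, with the base vertex first and the new vertices last, and orient the edges from smaller to larger numbers. Each triangle then reads $xy=z$ for three edges $x,y,z$. The group presented by all edges and triangles is the fundamental group of the complex with its vertices identified. This is $A*\Phi$, where $\Phi$ is free on $g^1,\dots,g^q$. With $g^0=1$, an edge from $i$ to $j$ represents an element $g^ia(g^j)^{-1}$ with $a\in A$, and the loop labelled $z$ represents $z$.

Let $Z$ be the family of edges that are not loops. Using the natural map $A^M\to C_2$, regard them as elements of $C_3=C_2*\Phi^M$, and put
\[
C=C_3[Z].
\]
This is allowed: for $z\in Z$ ending at $j$, we can replace the free generators $g^j_m$ of $\Phi^M$ by the $z_m$.

Every edge now has a frame, and the frames of the entries of $\xx$ lie in $\iota_0\Theta$. So each triangle $xy=z$ defines an $M$-homomorphism $\iota_k:\Theta\to C$. If its three vertices are distinct, a change of free generators shows that $\langle x,y\rangle^M$ embeds in $C_3$. Otherwise $x$ is a loop, $B_x\leq C_2$, and a change of free generators shows that $B_x*\langle y\rangle^M$ embeds in $C_3$. In both cases $\iota_k$ is injective by (F1).

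By construction, $C$ is generated by $\iota_0\Theta$, by the frames $B_z$ for $z\in Z_0\cup Z$, and by $(A*\Phi)^M$. The only further relations identify each $z_m\in(A*\Phi)^M$, for $z$ an edge, with the corresponding element of its frame. We eliminate $(A*\Phi)^M$ using its presentation by triangles. What remains are the relations of $\iota_0\Theta$, the relations of the frames, and the relations $x_my_m=z_m$. Every edge lies in a triangle, so this is (1).

Finally, $C$ is obtained from $S^M$ by successive amalgamations with torsion-free groups. At each stage a nontrivial finite subgroup fixes exactly one vertex of the Bass--Serre tree, and the same is true for the free product $S^M$. This gives (3).
\end{proof}

We need one consequence of (3). Every embedding $E\to C$ is conjugate to $s\mapsto\alpha(s)_m$ for some $m\neq0$ and $\alpha\in\Aut(E)$. Both $m$ and the class of $\alpha$ in $\Out(E)=\{\pm\}$ are unique. We call them the \emph{colour} and the \emph{sign} of the embedding. Thus $\theta$ has sign $-$. The image of any such embedding has trivial centralizer in $C$. By (4), two embeddings $E\to P$ with the same colour and sign are conjugate in $P$.

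\section{Kazhdan groups with prescribed endomorphisms}\label{sec:main}

\subsection{The group}
Suppose that $M$ is recursively presented, and let $C$ be given by Proposition~\ref{prop:C}. Consider the following $r+8$ pairs $(\alpha,\alpha')$ of $M$-embeddings of $\Theta$ or $B$ in $C$:
\begin{enumerate}
\item[(a)] $(\iota_k,\iota_0)$, for $1\leq k\leq r$;
\item[(b)] the frame of $\iota_0(x)$ and the frame of $[e,h]$, for each $x\in\xx$;
\item[(c)] the frame of $h$ taken twice, and the frame of $eh$ taken twice.
\end{enumerate}
Choose $n\geq\max(30,r+11)$ such that $n-1$ is a prime congruent to $1$ modulo $4$. Index these pairs as $(\alpha_J,\alpha'_J)$ by distinct sets $J\subset\{1,\dots,n\}$ with $3\leq|J|<n$. When $|J|$ is $1$ or $2$, let $\alpha_J=\alpha'_J$ be the identity of $C$. Let $\JJ$ consist of all these sets, and take $\Gamma$ from Proposition~\ref{prop:graph}.

Let $\delta_J:C\to C^n$ be the diagonal embedding supported on the coordinates in $J$. Define $\delta^\pm:P\to C^n$ by
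\[
\delta^+(p)=(p,p,\dots,p),\qquad \delta^-(p)=(\theta p,p,\dots,p).
\]
Put $C$ at each site, $C^n$ at each block, and $P$ at each connector. The edge from $\beta$ to $\sigma_J\beta$ identifies $\alpha_J(x)$ at the site with $\delta_J\alpha'_J(x)$ at the block. The connector between $\beta_k$ and $\beta_{k+1}$ is attached to $\beta_k$ by $\delta^+$ and to $\beta_{k+1}$ by $\delta^-$.

Let $G$ be the colimit, and write $x^{(v)}$ for the copy of $x\in C$ at the site $v$. All the maps above are equivariant, so $G$ is an $M$-group. At a block, different edge groups have different supports, except for $\delta^+(P)$ and $\delta^-(P)$, which intersect trivially because $P\cap P'=1$. So Proposition~\ref{prop:cone} applies, with the blocks as high vertices. By Proposition~\ref{prop:T}, $G$ has property~$T$.

\begin{lem}\label{lem:fp}
The group $G$ is finitely presented, and is generated by the elements $[e,h]^{(v)}$.
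\end{lem}

\begin{proof}
We present $G$ on the generators of the groups $C^{(v)}$. The commutations in the blocks and the identifications along edges need only finitely many relations, since $C$ and the edge groups are finitely generated. The remaining relators are the $R(\iota_k\xx)$ at each site. Those with $k=0$ follow from finitely many relations, by Proposition~\ref{prop:C}(2).

Let $k\geq1$. By (a), each entry of $\iota_k\xx$ at a site $v$ is the product of the corresponding entries of $\iota_0\xx$ at some sites $v_1,\dots,v_d$ whose generators commute. For $w\in R$, our finitely many relations therefore imply
\[
w(\iota_k\xx)^{(v)}=w(\iota_0\xx)^{(v_1)}\cdots w(\iota_0\xx)^{(v_d)}=1 .
\]
So $G$ is finitely presented.

By (b), the subgroup generated by the $[e,h]^{(v)}$ contains $\iota_0\Theta$ at every site. By (a), it then contains every $\iota_k\Theta$ at every site, and these generate $G$.
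\end{proof}

\subsection{Its endomorphisms}
The vertices of $X$ in the orbits of blocks are also called blocks. The stabilizer of one is identified with $C^n$ up to an inner automorphism. A homomorphism from $E$ to this stabilizer is \emph{full} if its $n$ coordinates are injective. Each coordinate then has a well-defined colour and sign.

\begin{lem}\label{lem:edge}
The image of a full homomorphism $\omega$ fixes at most one edge at the block. If it fixes one, then all the colours are equal. The edge is then of type $\delta^+$ if all the signs are equal, and of type $\delta^-$ otherwise.
\end{lem}

\begin{proof}
A fixed edge is a coset $gG_\epsilon$ such that $g^{-1}\omega g$ takes values in $G_\epsilon$. Comparing supports shows that $G_\epsilon=\delta^\pm(P)$, so $g^{-1}\omega g=\delta^\pm\eta$ for an embedding $\eta:E\to P$. All coordinates have the colour of $\eta$. They also have the sign of $\eta$, except that for $\delta^-$ the first has the opposite sign.

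Thus $\omega$ determines the type of the edge and the colour and sign of $\eta$. So it determines $\eta$ up to conjugacy in $P$. Since $\omega(E)$ has trivial centralizer in $C^n$, it determines the coset.
\end{proof}

\begin{prop}\label{prop:rigid}
Every endomorphism $\phi$ of $G$ is conjugate to the action of exactly one $m\in M$.
\end{prop}

\begin{proof}
\emph{Step 1: if $\phi$ kills one copy of $S$, it is trivial.} Let $V_0$ be the set of sites $v$ with $\phi(S^{(v)})=1$. The diagonal normally generates $S\times S$, so $\sigma_{ij}^{-1}V_0$ is contained in both $\sigma_i^{-1}V_0$ and $\sigma_j^{-1}V_0$. These sets have the same size, so all the $\sigma_i^{-1}V_0$ are equal. By the connectedness in Proposition~\ref{prop:graph}(1), $V_0$ is empty or all of $V$. In the second case $\phi$ kills every $[e,h]^{(v)}$, so it is the action of $0$ by Lemma~\ref{lem:fp}. We assume from now on that $V_0$ is empty.

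\emph{Step 2: blocks go to blocks.} Consider the subgroup $S^n$ at the block $\beta_k$. Its normal subgroups are products of factors, so $\phi$ is injective on it. Its image fixes a vertex. Finite subgroups of $C$ have order at most $|S|$, so this vertex is a block $\gamma_k\beta_{k'}$, with $\gamma_k\in G$. For the same reason, each coordinate there is nontrivial on at most one factor of $S^n$. Hence factors and coordinates correspond bijectively.

All automorphisms of $S$ are inner, so by Proposition~\ref{prop:C}(3) we can choose $\gamma_k$ such that
\begin{equation}\label{eq:block}
\phi(s^1,\dots,s^n)=\gamma_k\,\big(s^{\tau(1)}_{m_1},\dots,s^{\tau(n)}_{m_n}\big)\,\gamma_k^{-1}.
\end{equation}
Here the tuple on the left lies at $\beta_k$ and the tuple on the right at $\beta_{k'}$. The permutation $\tau$ and the elements $m_i\neq0$ depend on $k$.

\emph{Step 3: consecutive blocks agree.} Let $k<\ell$, and let $\omega$ be the restriction of $\phi$ to the copy of $E$ at the connector between $\beta_k$ and $\beta_{k+1}$. It is full at both $u=\gamma_k\beta_{k'}$ and $u^+=\gamma_{k+1}\beta_{(k+1)'}$. At $u$ all its signs are $+$, while at $u^+$ exactly one is $-$. So $u\neq u^+$, and $\omega(E)$ fixes a geodesic edge path from $u$ to $u^+$.

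By Lemma~\ref{lem:edge}, the $m_i$ at $\beta_k$ all equal some $m$, and the first edge of the path has type $\delta^+$. In particular $k'<\ell$. By \eqref{eq:block} and the uniqueness in the lemma, this edge is the $\gamma_k$-translate of the edge of $\Gamma$ of type $\delta^+$ at $\beta_{k'}$. A connector has only two edges in $G\Gamma$, so the path continues to $\gamma_k\beta_{k'+1}$. There $\omega(s)=\gamma_k\delta^-(s_m)\gamma_k^{-1}$, which is full and so fixes no further edge. Hence $u^+=\gamma_k\beta_{k'+1}$.

It follows that $(k+1)'=k'+1$ and that $g=\gamma_k^{-1}\gamma_{k+1}$ lies in the group of $\beta_{k'+1}$. Compare the last formula for $\omega$ with \eqref{eq:block} at $\beta_{k+1}$. The colours show that all the $m_i$ there equal $m$, and the signs show that $\tau(1)=1$ there. So $g$ centralizes $\delta^-(E_m)$, and $g=1$.

Thus $m$ and $\gamma_k$ do not depend on $k$. The map $k\mapsto k'$ of $\{1,\dots,\ell\}$ preserves successors, so it is the identity. After conjugating $\phi$, we may assume that every $\gamma_k$ is $1$.

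\emph{Step 4: sites are preserved.} Let $v=\sigma_i\beta$. Choose $j\neq i$ and write $v=\sigma_j\beta'$, so that $\beta'\neq\beta$. Then $\phi(S^{(v)})$ lies in $G_\beta\cap G_{\beta'}$, hence in $C^{(v)}$ by Proposition~\ref{prop:cone}(3). So every $\tau$ is the identity, and $\phi(s^{(v)})=s_m^{(v)}$ for all $s\in S$.

It follows that $\phi(C^{(v)})$ centralizes the product of the groups $S_m$ in the other $n-1$ coordinates of $\beta$. This product is too large to fix an edge, so $\beta$ is its only fixed vertex. Its centralizer therefore lies in $G_\beta$, where it is the $i$-th factor. Hence $\phi(C^{(v)})\subset C^{(v)}$.

\emph{Step 5: conclusion.} Now $\phi$ preserves the group of every site and every block. By Proposition~\ref{prop:cone}(3) it preserves the edge groups between them, and by (c) these include $B_h$ and $B_{eh}$ at each site. So at each site $\phi(h)\in B_h$ and $e_m\phi(h)\in B_{eh}$. Proposition~\ref{prop:C}(5) gives $\phi(h)=h_m$. Thus $\phi$ agrees with $m$ on the generators $[e,h]^{(v)}$.

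For uniqueness, a nonzero $m$ is nontrivial on $S$. If $m$ and $m'$ are nonzero and have conjugate actions, the conjugating element takes $S_m^n$ to $S_{m'}^n$ at a block $\beta$. Both groups fix only the vertex $\beta$, so the element lies in $G_\beta$. Then $m=m'$ by Proposition~\ref{prop:C}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have just proved that (1) implies (3) when $0\neq1$. The one-element monoid comes from the trivial group. Clearly (3) implies (2).

Suppose that $G$ is finitely presented. The tuples of words that define endomorphisms of $G$ can be enumerated, and we take them as generators of $\EE(G)$. Composites are computed by substitution, and conjugacy of two endomorphisms is a recursively enumerable condition. So (2) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:countable}]
In the proof of Proposition~\ref{prop:C}, take $H$ to be free on $\xx$, so that $C_1=\Theta$. This needs no hypothesis on the countable monoid $M$, and gives every conclusion except (2). That conclusion was used only to show that $G$ is finitely presented.
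\end{proof}

\section{Retracts}\label{sec:retracts}

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
Let $M(\CC)$ act on $G$ as in Theorem~\ref{thm:main}. The identity $1_U$ of an object $U$ is an idempotent, and we let $G_U$ be its image. Being a retract of $G$, this group is finitely presented and has property~$T$. The elements of $\CC(U,U')=1_{U'}M(\CC)1_U$ map $G_U$ to $G_{U'}$, which defines the functor.

Let $f:G_U\to G_{U'}$ be a homomorphism. Then $f\circ1_U$ is the conjugate of some $m\in M(\CC)$ by some $\gamma\in G$. Composing with $1_U$ and $1_{U'}$ shows that $f$ is the conjugate of $1_{U'}m1_U$ by $1_{U'}(\gamma)\in G_{U'}$. Conversely, two elements of $\CC(U,U')$ with conjugate restrictions to $G_U$ are conjugate as endomorphisms of $G$, and so are equal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For (1), take $M=Q\sqcup\{0\}$. An endomorphism that is invertible in $\EE(G)$ is an automorphism.

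For (2), adjoin a zero to the monoid $\langle p,q\mid pq=1\rangle$. Then $q$ is injective, and its image is that of the idempotent $qp\neq1$.

For (3), apply Theorem~\ref{thm:cat} to the category with infinitely many objects whose morphisms are the identities and zero morphisms distinct from them.
\end{proof}

\section{An expander with extra edges}\label{sec:graph}

It remains to prove Proposition~\ref{prop:graph}. We use the following result of Lubotzky, Phillips and Sarnak \cite{LPS}. If $n-1$ is a prime congruent to $1$ modulo $4$, there are connected bipartite $n$-regular graphs of arbitrarily large girth whose eigenvalues other than $\pm n$ have modulus at most $2\sqrt{n-1}$. The extra edges come from the switching argument of Erd\H{o}s and Sachs \cite{ES}.

\begin{lem}\label{lem:match}
Let a finite graph have valence at most $d$ and girth at least $g$. Let $V'$ and $V''$ be disjoint sets of vertices of the same size. If this size is large enough in terms of $d$ and $g$, then a perfect matching between $V'$ and $V''$ can be added so that the girth remains at least $g$.
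\end{lem}

\begin{proof}
Add a largest partial matching that keeps the girth at least $g$, and suppose that $x\in V'$ and $y\in V''$ are unmatched. Let $N$ be the set of vertices within distance $g$ of $\{x,y\}$ in the enlarged graph. Its size is bounded in terms of $d$ and $g$.

Every vertex of $V''\setminus N$ is matched, for otherwise we could join it to $x$. If $|V''|>2|N|$, some matching edge $x'y'$ therefore misses $N$, with $x'\in V'$. Replace it by $xy'$ and $x'y$. A cycle through a new edge contains a path of old edges from $\{x,y\}$ to $\{x',y'\}$, or one from $x'$ to $y'$. The first has length more than $g$. The second has length at least $g-1$, since it formed a cycle with $x'y'$. So we have a larger admissible matching, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Take a large graph of \cite{LPS} with girth at least $24$ and sides $V$ and $W$. Being regular and bipartite, it is a union of $n$ perfect matchings, which we take as $\sigma_1,\dots,\sigma_n$. Add the other matchings $\sigma_J$ one at a time using Lemma~\ref{lem:match}, keeping the girth at least $24$.

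Now add a disjoint path of length $2|W|-2$. By the lemma again, match its $|W|$ alternate vertices with $W$, and then contract the edges of this last matching. Contracting a matching at most halves the girth. Numbering $W$ along the path gives $\Gamma$.
\end{proof}

\section{Problems}

Can the group in Theorem~\ref{thm:main} be taken torsion-free? We used finite subgroups only to rule out unwanted endomorphisms.

Which monoids are $\EE(G)$ for a group $G$ with a finite classifying space? Does property~$T$ restrict the answer?

If $M$ has solvable word problem, can $G$ be chosen with solvable word problem?

\end{document}
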